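\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Fock}{\mathcal{F}}
\newcommand{\tensor}{\mathcal{T}_+}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\linf}{\ell^\infty(\Omega)}
\DeclareMathOperator{\Arv}{Arv}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The isomorphism problem for tensor algebras]{The isomorphism problem for tensor algebras of subproduct systems and stochastic matrices}
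\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two subproduct systems over arbitrary C*-algebras, or over arbitrary W*-algebras, have isometrically isomorphic tensor algebras if and only if they are unitarily isomorphic up to a *-isomorphism of the coefficient algebras. Dor-On and Markiewicz proved this for the systems arising from stochastic matrices. The case of product systems solves the isometric isomorphism problem for tensor algebras of C*-correspondences, which goes back to Muhly and Solel. We also remove the finiteness hypothesis from the algebraic classification of Dor-On and Markiewicz: over any countable state space, the tensor algebras of two stochastic matrices are algebraically isomorphic if and only if their subproduct systems are similar. We express this condition in terms of transition probabilities.
\end{abstract}
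\maketitle

\section{Introduction}

This paper concerns the question of how much of a subproduct system can be recovered from its non-self-adjoint tensor algebra. We answer it for isometric isomorphisms, with no restriction on the system or on its coefficient algebra. For the systems that arise from stochastic matrices, we also answer it for algebraic isomorphisms.

A subproduct system over $\M$ is a sequence $X=(X_n)$ of correspondences with $X_0=\M$ and compatible inclusions $X_{n+m}\subseteq X_n\otimes X_m$. The notion is due to Shalit and Solel~\cite{SS} over W*-algebras, and was studied over C*-algebras by Viselter~\cite{Vis}. The tensor algebra $\tensor(X)$ is the norm-closed algebra generated by the shifts on the Fock module $\bigoplus X_n$. When $X_n=E^{\otimes n}$, it is the tensor algebra $\tensor(E)$ of Muhly and Solel~\cite{MS98}.

Muhly and Solel~\cite{MS00} proved that an \emph{aperiodic} C*-correspondence is determined by its tensor algebra. Without aperiodicity, positive results were obtained for directed graphs by Katsoulis and Kribs~\cite{KaKr} and Solel~\cite{Sol}, and for weighted partial systems by Dor-On~\cite{Dor}. After work of Davidson and Kakariadis~\cite{DK} and of Kakariadis and Katsoulis~\cite{KK}, Katsoulis and Ramsey~\cite{KR} settled the case of completely isometric isomorphisms for unital multivariable C*-dynamical systems. The problem for general C*-correspondences is recorded as open in \cite{KR} and \cite{HS}.

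For subproduct systems over $\cc$, the isomorphism problem was solved for finite dimensional fibers by Davidson, Ramsey and Shalit~\cite{DRS} and Kakariadis and Shalit~\cite{KS}, and for arbitrary fibers by Hartz and Shalit~\cite{HS}. Dor-On and Markiewicz~\cite{DM} treated the systems $\Arv(P)$ over $\linf$ attached to stochastic matrices $P$ on a countable set $\Omega$. They showed that isometric isomorphism of the tensor algebras amounts to unitary isomorphism of the systems \cite[Theorem~7.27]{DM}. For \emph{finite} $\Omega$, they showed that algebraic isomorphism amounts to similarity \cite[Theorem~7.28]{DM}. Chen, Dor-On, Hui, Linden and Zhang~\cite{CDHLZ} later described the isometric classification of irreducible matrices by Doob transforms.

Our main results strengthen both theorems of \cite{DM}. Let $X$ and $Y$ be any two subproduct systems over C*-algebras, or any two over W*-algebras. We prove in Theorem~\ref{thm:A} that $\tensor(X)$ and $\tensor(Y)$ are isometrically isomorphic if and only if $X$ and $Y$ are unitarily isomorphic. In particular, every C*-correspondence is determined by its tensor algebra. Next, let $P$ and $Q$ be stochastic matrices over any countable set. We prove in Theorem~\ref{thm:B} that their tensor algebras are algebraically isomorphic if and only if $\Arv(P)$ and $\Arv(Q)$ are similar. For irreducible matrices this means that, after relabeling the states, $Q^{(n)}_{ij}$ is uniformly comparable to $s^nP^{(n)}_{ij}h(j)/h(i)$ for some $s>0$ and some positive function $h$. We do not decide whether bounded isomorphism implies similarity for arbitrary subproduct systems.

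The difficulty in these problems is that an isomorphism may move the vacuum. The usual remedy is to correct it, either by a M\"obius automorphism, as in \cite{KR} following \cite{MS08}, or by a product of rotations, as in the ``disc trick'' of \cite{DRS} used in \cite{DM,HS}. In general neither correction is available at the outset. The moved vacuum need not be a vector of the correspondence, it may have norm one, and a M\"obius map need not respect the relations of the system. Our proof of Theorem~\ref{thm:A} makes no correction. We show that the linear parts of the isomorphism and of its inverse are adjoint to each other, and we deduce from uniqueness of triangular factorization that they respect the relations. For Theorem~\ref{thm:B} we follow the outline of \cite{DM}, but we treat the diagonal and the filtration without finiteness, and we construct the rotations by extending a group character.

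The paper is organized as follows. Section~\ref{sec:prelim} fixes conventions. Section~\ref{sec:isometric} treats isometric isomorphisms for general subproduct systems. Section~\ref{sec:stochastic}, which does not depend on it, treats algebraic isomorphisms for stochastic matrices.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Hilbert modules}
Inner products are linear in the second variable, and $|\xi|^2=\la\xi,\xi\ra$. A W*-correspondence is self-dual and has a unital normal left action. Tensor products and direct sums of W*-correspondences are the self-dual ones. We use the following facts from \cite{Pas}. A self-dual module over a W*-algebra is a dual space, whose weak* topology is called the $\sigma$-topology. Bounded module maps between such modules are adjointable and $\sigma$-continuous, and they have polar decompositions. In particular, a bounded module map on a tensor product is determined by its values on elementary tensors.

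If $E$ is a C*-correspondence over a unital C*-algebra $\M$ with unital left action, then the Banach bidual $E^{**}$ is a W*-correspondence over $\M^{**}$. It is the self-dual completion of $E\otimes_\M\M^{**}$; see \cite[Section~8.5]{BLM}. Consequently $(E^{\otimes n})^{**}=(E^{**})^{\otimes n}$.

A vector $a$ is \emph{central} if $da=ad$ for all $d\in\M$. Equivalently, $\xi\mapsto\la a,\xi\ra$ is a bimodule map. In that case $\la a,a\ra$ lies in the center of $\M$. We will also use the elementary observation that, for $d\ge0$,
\begin{equation}\label{eq:order}
T^*T\le d\quad\Longleftrightarrow\quad \|T(d+\varepsilon)^{-1/2}\|\le1\ \text{ for all }\varepsilon>0 .
\end{equation}

\subsection*{Subproduct systems}
We work with subproduct systems in standard form.

\begin{defi}
Let $E$ be a C*-correspondence over a C*-algebra $\M$ (the \emph{C*-case}), or a W*-correspondence over a W*-algebra $\M$ (the \emph{W*-case}). A \emph{subproduct system} with first fiber $E$ is a sequence $X_n=\Pi_nE^{\otimes n}$, $n\geq 0$, where the $\Pi_n=\Pi^X_n$ are self-adjoint bimodule projections such that $\Pi_0=1$, $\Pi_1=1$, and $\Pi_{n+m}\le\Pi_n\otimes1$ and $\Pi_{n+m}\le1\otimes\Pi_m$ for $n,m\ge1$. For $\xi\in X_n$ and $\eta\in X_m$ we write $\xi\eta=\Pi_{n+m}(\xi\otimes\eta)$.
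\end{defi}

A system defined by coisometric multiplication maps, as in \cite{SS,Vis,DM}, takes this form when $X_n$ is identified with the range of the adjoint of the multiplication $X_1^{\otimes n}\to X_n$. In the C*-case we allow $\M$ to be non-unital, and the left action to be degenerate or non-injective.

\begin{defi}
Let $X$ and $Y$ be subproduct systems over $\M$ and $\N$. A \emph{similarity} $V:X\to Y$ is a sequence of linear bijections $V_n:X_n\to Y_n$ such that $V_0$ is a *-isomorphism, $V_{n+m}(\xi\eta)=V_n(\xi)V_m(\eta)$ for all $n,m\ge0$, and $\sup_n\max\{\|V_n\|,\|V_n^{-1}\|\}<\infty$. It is a \emph{unitary isomorphism} if also $\la V_n\xi,V_n\xi'\ra=V_0(\la\xi,\xi'\ra)$ for all $\xi,\xi'\in X_n$.
\end{defi}

\subsection*{Tensor algebras}
Each $\xi\in X_n$ defines a shift $S_\xi:\eta\mapsto\xi\eta$ on $\Fock_X=\bigoplus X_n$, with $\|S_\xi\|=\|\xi\|$. The tensor algebra $\tensor(X)$ is the closed linear span of all the shifts, and we identify $\M$ with the shifts of degree zero. Averaging over the gauge action gives contractive bimodule maps $\Phi_n:\tensor(X)\to X_n$. Every $T$ is the norm limit of the Ces\`aro means of its Fourier series $\sum S_{\Phi_n(T)}$, and
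\begin{equation}\label{eq:product}
\Phi_n(TT')=\sum_{j=0}^n\Phi_j(T)\Phi_{n-j}(T').
\end{equation}
See \cite[Proposition~6.2]{DM}, whose proof applies in both cases. The gauge action and its Poisson integrals give contractive homomorphisms $\alpha_z$, $|z|\le1$, with $\Phi_n\alpha_z=z^n\Phi_n$. The map $z\mapsto\alpha_z(T)$ is norm continuous for each $T$.

Conjugation by $\bigoplus V_n$ turns a unitary isomorphism into a graded completely isometric isomorphism of tensor algebras. In the W*-case it turns a similarity into a graded completely bounded isomorphism.

\subsection*{Stochastic matrices}
Let $P$ be a stochastic matrix over a countable set $\Omega$, and write $P^{(n)}_{ij}=(P^n)_{ij}$. The system $\Arv(P)$ over $\linf$ is computed in \cite[Theorem~3.4]{DM}. After multiplying the entries used there by $(P^{(n)}_{ij})^{1/2}$, it has the following description. The fiber $\Arv(P)_n$ consists of the matrices $x$ which vanish wherever $P^n$ does, and for which
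\begin{equation}\label{eq:norm}
\|x\|^2=\sup_j\sum_{i\,:\,P^{(n)}_{ij}>0}\frac{|x_{ij}|^2}{P^{(n)}_{ij}}<\infty .
\end{equation}
The sum over $i$ is the $j$-th coordinate of $\la x,x\ra$, and the multiplication is the matrix product. We write $\tensor(P)$ for $\tensor(\Arv(P))$. By \cite[Theorem~7.2]{DM}, every algebraic isomorphism $\tensor(P)\to\tensor(Q)$ is bounded.

\section{Isometric isomorphisms of tensor algebras}\label{sec:isometric}

Throughout this section $X$ and $Y$ are subproduct systems over $\M$ and $\N$, both in the C*-case or both in the W*-case, and $\varphi:\tensor(X)\to\tensor(Y)$ is an isometric isomorphism.

\subsection*{Reduction to W*-correspondences}
In the C*-case we first adjoin a new unit to $\M$, acting as the identity on every fiber. The original tensor algebra sits isometrically in the new one, as an ideal of codimension one. Indeed, an operator in the C*-algebra generated by the original shifts maps the new unit into $\Fock_X$, and therefore vanishes if it vanishes on $\Fock_X$. Meyer's theorem \cite[Theorem~2.1.13]{BLM} says that a contractive homomorphism into $B(K)$, defined on a subalgebra of $B(H)$ not containing $1_H$, remains contractive when extended unitally. Hence $\varphi$ extends to an isometric isomorphism of the unitized algebras. The unitary isomorphism that we construct will agree with $\varphi$ in degree zero, so it will restrict to the original systems. Thus we may assume that $\M$ and $\N$ are unital and act unitally.

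Now $\varphi|_\M$ is a unital contractive homomorphism, so it preserves adjoints and takes values in $\tensor(Y)\cap\tensor(Y)^*=\N$. The same applies to $\varphi^{-1}$. After a base change, we may assume that $\N=\M$ and that $\varphi$ is the identity on $\M$.

In the W*-case, let $\A=\tensor(X)$, let $\mathcal C$ be the C*-algebra that it generates, and let $\pi$ be the identity representation of $\mathcal C$ on $\Fock_X$. In the C*-case, replace $\M$, $X_n$, $\Pi_n$, $\A$, $\mathcal C$, $\varphi$ and the maps $\xi\mapsto S_\xi$ by their biduals, keeping the same symbols. Let $\pi$ be the normal extension of the natural representation on the Fock module of the bidual system. In both cases $X$ is now a system of W*-correspondences, with first fiber $E$, and the following hold.

\begin{enumerate}
\item[(E1)] $\A$ is a closed unital subalgebra of the C*-algebra $\mathcal C$, and $\pi:\mathcal C\to\mathcal L(\Fock_X)$ is a unital *-homomorphism. The elements $S_\xi\in\A$ satisfy $S_\xi S_\eta=S_{\xi\eta}$, and $\pi(S_\xi)$ is the shift by $\xi$.
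\item[(E2)] For $\xi_1,\xi_2\in E$ we have $[S_{\xi_i}^*S_{\xi_j}]\le[\la\xi_i,\xi_j\ra]$ in $M_2(\mathcal C)$.
\item[(E3)] The span of the $S_\xi$ is norm dense in $\A$ in the W*-case, and weak* dense in the C*-case. In the latter case $\pi$, $\varphi$ and $\varphi^{-1}$ are weak* continuous, and multiplication is separately weak* continuous.
\end{enumerate}

Only (E2) needs comment. On the Fock module it holds because $\Pi_n$ is a contraction. It follows that $(\xi_1,\xi_2)\mapsto[S_{\xi_1}\ S_{\xi_2}]$ is a contractive $M_2(\M)$-module map on the Hilbert module of rows. Its bidual is again such a map, and \eqref{eq:order} gives (E2).

Define $\B$ from $Y$ in the same way, and put $F=Y_1$. For $T$ in $\A$ or $\B$, let $\Phi_n(T)$ be the $n$-th component of $\pi(T)1$. By (E3), formula \eqref{eq:product} remains valid. Since $\varphi$ is isometric and fixes $\M$, \eqref{eq:order} shows that for $T\in\A$ and $d\in\M$,
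\begin{equation}\label{eq:bessel}
T^*T\le d\quad\Longrightarrow\quad\varphi(T)^*\varphi(T)\le d\quad\Longrightarrow\quad\sum_n|\Phi_n\varphi(T)|^2\le d .
\end{equation}
The same holds for $\varphi^{-1}$.

\subsection*{The M\"obius form of an isomorphism}
The maps $\xi\mapsto\Phi_n\varphi(S_\xi)$ are bounded bimodule maps. By self-duality there are central vectors $a\in E$ and $b\in F$, of norm at most one, and bounded bimodule maps $B:E\to F$ and $C:F\to E$, such that
\[
\Phi_0\varphi(S_\xi)=\la a,\xi\ra,\quad\Phi_1\varphi(S_\xi)=B\xi,\quad
\Phi_0\varphi^{-1}(S_\eta)=\la b,\eta\ra,\quad\Phi_1\varphi^{-1}(S_\eta)=C\eta .
\]
For $\xi_1,\dots,\xi_n\in E$, formula \eqref{eq:product} gives
\begin{equation}\label{eq:jets}
\begin{aligned}
\Phi_0\varphi(S_{\xi_1}\cdots S_{\xi_n})&=\la a,\xi_1\ra\cdots\la a,\xi_n\ra,\\
\Phi_1\varphi(S_{\xi_1}\cdots S_{\xi_n})&=\sum_{i=1}^n\la a,\xi_1\ra\cdots\la a,\xi_{i-1}\ra\,(B\xi_i)\,\la a,\xi_{i+1}\ra\cdots\la a,\xi_n\ra .
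\end{aligned}
\end{equation}

The first lemma is a version, for subproduct systems, of the familiar computation that a M\"obius transform of a row isometry is a row isometry; compare \cite{MS08} and \cite[Theorem~2.1]{KR}.

\begin{lemma}\label{lem:mobius}
Let $c\in E$ be central with $\|c\|<1$. Put $h=(1-\la c,c\ra)^{-1}$, and for $\xi\in E$ put
\[
R(\xi)=(1-S_c)^{-1}(S_\xi-\la c,\xi\ra),\qquad\Delta\xi=h(\xi-c\la c,\xi\ra).
\]
Then $\Delta$ is a positive invertible bimodule map on $E$, and $R(\xi)^*R(\xi)\le\la\xi,\Delta\xi\ra$.
\end{lemma}

\begin{proof}
The map $\Delta$ is the product of two commuting positive invertible bimodule maps. Put $y=R(\xi)$ and $u=\la c,\xi\ra$, so that $y+u=S_cy+S_\xi$. By (E2),
\[
(y+u)^*(y+u)\le y^*\la c,c\ra y+y^*u+u^*y+\la\xi,\xi\ra ,
\]
that is, $y^*h^{-1}y\le\la\xi,\xi\ra-u^*u$. Now replace $\xi$ by $h^{1/2}\xi$. Since $c$ is central, this replaces $y$ by $h^{1/2}y$ and $u$ by $h^{1/2}u$, and the assertion follows.
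\end{proof}

In the C*-case it can happen that $\|a\|=1$, for example for automorphisms of the $c_0$-sum of copies of the disc algebra. The following weaker statement will suffice.

\begin{lemma}\label{lem:interior}
The spectral projection of $\la a,a\ra$ for the set $\{1\}$ is zero.
\end{lemma}

\begin{proof}
Let $q$ be this central projection, and put $c=qa$. Then $S_c^*S_c\le\la c,c\ra=q$ and $\Phi_0\varphi(S_c)=q$. By \eqref{eq:bessel}, $Bc=0$.

Let $\xi\in qE$ satisfy $\la c,\xi\ra=0$, and put $T_N=\sum_{n<N}S_c^nS_\xi$. Since $T_N=S_\xi+S_cT_{N-1}$, (E2) gives $T_N^*T_N\le\la\xi,\xi\ra+T_{N-1}^*T_{N-1}$. Thus $\|T_N\|\le\sqrt N\|\xi\|$. On the other hand $\la a,\xi\ra=0$, so \eqref{eq:jets} gives $\Phi_1\varphi(T_N)=NB\xi$. Hence $B\xi=0$. Every vector of $qE$ is the sum of such a vector and an element of $c\M$, so $qB=0$.

By \eqref{eq:jets}, the bounded module map $f\mapsto q\Phi_1\varphi(S_{\Pi_nf})$ on $E^{\otimes n}$ vanishes on elementary tensors, and so it is zero. By (E3), $q\Phi_1\varphi=0$ on $\A$. As $\varphi$ is onto, $qF=0$. Therefore $qY_n=0$ for all $n\ge1$, and $qT=q\Phi_0(T)$ for all $T\in\B$. In particular $\varphi(S_c)=q\varphi(S_c)=q$. Hence $S_c=q$, and applying $\Phi_0$ gives $q=0$.
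\end{proof}

\begin{proposition}\label{prop:form}
We have $C=B^*$, and both $B$ and $B^*$ are injective. For $\xi\in E$, $\eta\in F$ and $n\ge1$,
\[
\Phi_n\varphi(S_\xi)=b^{n-1}(B\xi),\qquad\Phi_n\varphi^{-1}(S_\eta)=a^{n-1}(B^*\eta),
\]
where the products are taken in $Y$ and in $X$ respectively.
\end{proposition}

\begin{proof}
Let $p$ be the spectral projection of $\la a,a\ra$ for an interval $[0,s]$ with $s<1$. Put $c=pa$, and let $h$, $R$ and $\Delta$ be as in Lemma~\ref{lem:mobius}.

\emph{Step 1: a norm estimate.} For $\xi\in pE$ we have $\la c,\xi\ra=\la a,\xi\ra$, so $\Phi_0\varphi(S_\xi-\la c,\xi\ra)=0$. Also $\Phi_0\varphi((1-S_c)^{-1})=h$. Hence $\Phi_1\varphi(R(\xi))=hB\xi$. By Lemma~\ref{lem:mobius} and \eqref{eq:bessel}, $|hB\xi|^2\le\la\xi,\Delta\xi\ra$. Thus $hB\Delta^{-1/2}:pE\to pF$ is a contraction, and so is its adjoint.

Now fix $\eta\in pFp$, and put $\zeta=B^*\eta$ and $\xi=\Delta^{-1}h\zeta$. Both vectors lie in $pEp$. The estimate for the adjoint says that $\la\xi,\Delta\xi\ra\le|\eta|^2$. Moreover $\xi-c\la c,\xi\ra=\zeta$. Therefore
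\begin{equation}\label{eq:R}
R(\xi)=(1-S_c)^{-1}S_\zeta-\la c,\xi\ra,\qquad R(\xi)^*R(\xi)\le|\eta|^2 .
\end{equation}
Put $T=\varphi^{-1}(S_\eta)$. By (E2) and \eqref{eq:bessel}, also $T^*T\le|\eta|^2$. We will show that $T$ and $R(\xi)$ have the same Fourier coefficients.

\emph{Step 2: two kernel vectors.} Put $Z=p(1-S_c)^{-1}$, and define vectors in $\Fock_X$ by the norm convergent series
\[
k=\pi(Z)1=p+\sum_{n\ge1}c^n,\qquad g=\pi\big((1-S_c)^{-1}S_\zeta\big)k=\sum_{i,j\ge0}c^i\zeta c^j .
\]
We claim that for every $A\in\A$,
\begin{equation}\label{eq:kernels}
\la k,\pi(A)1\ra=p\Phi_0\varphi(A),\qquad\la g,\pi(A)1\ra=\la\eta,\Phi_1\varphi(A)\ra .
\end{equation}
This is clear for $A\in\M$. For $n\geq1$ and an elementary tensor $f\in E^{\otimes n}$, formula \eqref{eq:jets} and $\eta=p\eta p$ give
\[
\la c^{\otimes n},f\ra=p\Phi_0\varphi(S_{\Pi_nf}),\qquad
\Big\la\sum_{i+j=n-1}c^{\otimes i}\otimes\zeta\otimes c^{\otimes j},f\Big\ra=\la\eta,\Phi_1\varphi(S_{\Pi_nf})\ra .
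\]
All four expressions are bounded module maps of $f$, so these identities hold for all $f\in E^{\otimes n}$. Taking $f\in X_n$ gives \eqref{eq:kernels} for $A=S_f$, and the claim follows from (E3).

\emph{Step 3: equality.} The vector $k$ is central, and \eqref{eq:kernels} with $A=Z$ gives $\la k,k\ra=ph$. By Step~1,
\[
|\pi(T)k|^2\le h|\eta|^2\qquad\text{and}\qquad|\pi(R(\xi))k|^2\le h|\eta|^2 .
\]
Next, $\pi(T)k=\pi(TZ)1$, and the first two Fourier coefficients of $\varphi(TZ)=S_\eta\varphi(Z)$ are $0$ and $\eta h$. So \eqref{eq:kernels} gives $\la k,\pi(T)k\ra=0$ and $\la g,\pi(T)k\ra=h|\eta|^2$. By \eqref{eq:R}, $\pi(R(\xi))k=g-k\la c,\xi\ra$. Consequently
\begin{equation}\label{eq:pairing}
\la\pi(R(\xi))k,\pi(T)k\ra=h|\eta|^2 .
\end{equation}
Expanding the square, we obtain $|\pi(R(\xi)-T)k|^2\le0$. Thus all Fourier coefficients of $(R(\xi)-T)Z$ vanish. Multiplying on the right by $1-S_c$, we find that the same is true of $(R(\xi)-T)p=R(\xi)-T$. By \eqref{eq:R},
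\[
\Phi_n\varphi^{-1}(S_\eta)=c^{n-1}\zeta=a^{n-1}(B^*\eta),\qquad n\ge1 .
\]
Furthermore, if $B^*\eta=0$ then $\xi=0$, and \eqref{eq:pairing} forces $\eta=0$.

Finally, let $\eta\in F$ be arbitrary, and apply these conclusions to $p\eta p$. The maps involved are bimodule maps, and $p\uparrow1$ as $s\uparrow1$ by Lemma~\ref{lem:interior}. Hence the formula for $\varphi^{-1}$ holds on all of $F$, and $B^*$ is injective. The case $n=1$ gives $C=B^*$. Exchanging $\varphi$ and $\varphi^{-1}$ gives the remaining assertions.
\end{proof}

\subsection*{Triangular factorization}
Since $\varphi$ need not preserve degrees, it is not evident that its linear part respects the relations of the two systems. The identity $C=B^*$ allows us to prove this.

\begin{proposition}\label{prop:intertwine}
For every $n$ we have $B^{\otimes n}\Pi^X_n=\Pi^Y_nB^{\otimes n}$.
\end{proposition}

\begin{proof}
For $0\le j\le n$, define $L^a_{nj}:E^{\otimes j}\to E^{\otimes n}$ by inserting copies of $a$ in all possible ways:
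\[
L^a_{nj}(\xi_1\otimes\cdots\otimes\xi_j)=\sum_{i_0+\dots+i_j=n-j}a^{\otimes i_0}\otimes\xi_1\otimes a^{\otimes i_1}\otimes\cdots\otimes\xi_j\otimes a^{\otimes i_j},
\]
with $L^a_{n0}(d)=a^{\otimes n}d$. Since $a$ is central, these are bounded bimodule maps. They form a lower triangular matrix $L^a$ with identities on the diagonal. The adjoint $(L^a_{nj})^*$ sends $\xi_1\otimes\cdots\otimes\xi_n$ to the sum of all the tensors obtained by replacing $n-j$ of the $\xi_i$ by $\la a,\xi_i\ra$. Define $L^b$ in the same way, let $D=\diag(B^{\otimes j})_{j\ge0}$, and put
\[
G=L^bD(L^a)^*,\qquad\text{that is,}\qquad G_{mn}=\sum_{j\le\min(m,n)}L^b_{mj}B^{\otimes j}(L^a_{nj})^* .
\]

In the algebra $\prod_mY_m$ of formal series, let $\beta=\sum_{i\ge0}b^i$. By Proposition~\ref{prop:form}, the Fourier series of $\varphi(S_\xi)$ is $\la a,\xi\ra+\beta\,(B\xi)$ for $\xi\in E$. Let $f=\xi_1\otimes\cdots\otimes\xi_n$, and expand the product
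\[
\big(\la a,\xi_1\ra+\beta(B\xi_1)\big)\cdots\big(\la a,\xi_n\ra+\beta(B\xi_n)\big)\,\beta ,
\]
using that $\beta$ commutes with $\M$. Its component of degree $m$ is $\Pi^Y_mG_{mn}f$. Therefore
\[
\Pi^Y_mG_{mn}f=\sum_{j=0}^m\Phi_j\varphi(S_{\Pi^X_nf})\,b^{m-j}.
\]
Both sides are bounded module maps of $f$, so this holds on all of $E^{\otimes n}$. In particular $\Pi^Y_mG_{mn}(1-\Pi^X_n)=0$.

By Proposition~\ref{prop:form}, the corresponding matrix for $\varphi^{-1}$ is $L^aD^*(L^b)^*=G^*$. So we also have $\Pi^X_n(G_{mn})^*(1-\Pi^Y_m)=0$, and it follows that $\Pi^Y_mG_{mn}=G_{mn}\Pi^X_n$ for all $m$ and $n$.

Now fix $N$ and truncate all matrices to the degrees $0,\dots,N$. This preserves the factorization of $G$. The symmetries $u=\diag(2\Pi^X_n-1)$ and $v=\diag(2\Pi^Y_n-1)$ satisfy $vGu=G$. Hence
\[
(L^b)^{-1}(vL^bv)\,(vDu)=D\,(L^a)^*\big(u(L^a)^*u\big)^{-1}.
\]
The left side is lower triangular with diagonal $vDu$. The right side is upper triangular with diagonal $D$. Thus $vDu=D$, which is the assertion.
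\end{proof}

\subsection*{Main results}
It remains to take a polar decomposition and, in the C*-case, to return from the bidual.

\begin{theorem}[Isometric classification of tensor algebras]\label{thm:A}
Let $X$ and $Y$ be subproduct systems, both over C*-algebras or both over W*-algebras. The following are equivalent.
\begin{enumerate}
\item There is a unitary isomorphism from $X$ to $Y$.
\item There is a graded completely isometric isomorphism from $\tensor(X)$ to $\tensor(Y)$.
\item There is an isometric isomorphism from $\tensor(X)$ to $\tensor(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only (3)$\Rightarrow$(1) needs proof, and we keep the notation above. Write $B=W|B|$. Since $B$ and $B^*$ are injective, $W:E\to F$ is unitary, and $|B|$ and $B$ have $\sigma$-dense ranges. Since $B$ is a bimodule map, so are $|B|$ and $W$.

By Proposition~\ref{prop:intertwine}, $\Pi^X_n$ commutes with $(B^{\otimes n})^*B^{\otimes n}$, and hence with its positive square root $|B|^{\otimes n}$. Therefore
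\[
(W^{\otimes n}\Pi^X_n-\Pi^Y_nW^{\otimes n})\,|B|^{\otimes n}=0 .
\]
The range of $|B|^{\otimes n}$ is $\sigma$-dense, so $W^{\otimes n}\Pi^X_n=\Pi^Y_nW^{\otimes n}$. The restrictions $V_n=W^{\otimes n}|_{X_n}$ thus form a unitary isomorphism. This completes the W*-case.

In the C*-case, let $E_0\subseteq E=E_0^{**}$ and $F_0\subseteq F=F_0^{**}$ be the original first fibers. Since $\varphi$ maps the original tensor algebras onto one another, $BE_0\subseteq F_0$ and $B^*F_0=CF_0\subseteq E_0$. Hence $B^*B$ leaves $E_0$ invariant, and so does $|B|$, which is a norm limit of polynomials in $B^*B$. The subspace $|B|E_0$ of $E_0$ is weak* dense in $E_0^{**}$, so it is norm dense in $E_0$ by the Hahn--Banach theorem. Likewise $BE_0$ is norm dense in $F_0$. Since $W|B|=B$, we conclude that $WE_0=F_0$. Thus $W^{\otimes n}$ maps $E_0^{\otimes n}$ onto $F_0^{\otimes n}$ and intertwines the original projections, as required.
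\end{proof}

Taking $\Pi_n=1$ for all $n$, we obtain the following.

\begin{corollary}[C*-correspondences]
Let $E$ and $F$ be C*-correspondences over $\M$ and $\N$. Then $\tensor(E)$ and $\tensor(F)$ are isometrically isomorphic if and only if there are a *-isomorphism $\rho:\M\to\N$ and a linear bijection $W:E\to F$ such that
\[
W(d\xi d')=\rho(d)W(\xi)\rho(d'),\qquad\la W\xi,W\xi'\ra=\rho(\la\xi,\xi'\ra)
\]
for all $d,d'\in\M$ and $\xi,\xi'\in E$.
\end{corollary}

\section{Algebraic isomorphisms of tensor algebras arising from stochastic matrices}\label{sec:stochastic}

In this section $P$ and $Q$ are stochastic matrices over a countable set $\Omega$, and isomorphisms are algebraic, hence bounded. We identify $x\in\Arv(P)_n$ with $S_x$. Let $p_i$ be the minimal projections of $\linf$. When $P^{(n)}_{ij}>0$, let $e^n_{ij}\in\Arv(P)_n$ be the matrix unit, so that $e^n_{ij}e^m_{jk}=e^{n+m}_{ik}$. The corner $p_iTp_j$ of $T\in\tensor(P)$ is encoded by the formal power series
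\[
T_{ij}(z)=\sum_n\Phi_n(T)_{ij}z^n,\qquad\text{and}\qquad(Tp_jT')_{ik}=T_{ij}T'_{jk}.
\]

\begin{defi}
A \emph{cocycle} for $P$, with values in an abelian group, is a family $c_n(i,j)$ indexed by the triples with $P^{(n)}_{ij}>0$, such that $c_{n+m}(i,k)=c_n(i,j)c_m(j,k)$ whenever $P^{(n)}_{ij}P^{(m)}_{jk}>0$.
\end{defi}

By \eqref{eq:norm}, entrywise multiplication by a $\torus$-valued cocycle is a unitary automorphism of $\Arv(P)$ which fixes $\linf$.

\subsection*{The diagonal and the characters}
Let $\chi$ be a bounded homomorphism from $\tensor(P)$ into a commutative C*-algebra, and let $f\in\tensor(P)$ be an idempotent. Then $s\mapsto\chi\alpha_s(f)$, $0\le s\le1$, is a continuous path of commuting projections, so it is constant. Hence
\begin{equation}\label{eq:idempotent}
\chi(f)=\chi(\Phi_0(f)).
\end{equation}

\begin{lemma}\label{lem:diagonal}
If $\varphi:\tensor(P)\to\tensor(Q)$ is an isomorphism, then the restrictions of $\Phi_0\varphi$ and $\Phi_0\varphi^{-1}$ to $\linf$ are mutually inverse *-automorphisms.
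\end{lemma}

\begin{proof}
For a projection $d\in\linf$, apply \eqref{eq:idempotent} with $\chi=\Phi_0\varphi$ and $f=\varphi^{-1}(d)$. This gives $d=\Phi_0\varphi\Phi_0\varphi^{-1}(d)$. Projections span a dense subspace, and the situation is symmetric, so the two restrictions are mutually inverse. Every algebra automorphism of $\linf$ is induced by a permutation of $\Omega$.
\end{proof}

We call $\varphi$ \emph{normalized} if $\Phi_0\varphi$ is the identity on $\linf$. By the lemma, this can be arranged by relabeling the states of $Q$. By \eqref{eq:idempotent}, inverses and compositions of normalized isomorphisms are normalized.

Let $\Lambda_P$ be the set of states $j$ such that $P_{jj}>0$ and no cycle through $j$ visits another state. For $j\in\Lambda_P$ put $u_j=P_{jj}^{1/2}e^1_{jj}$. We say that a character $\chi$ \emph{lies over} $j$ if $\chi(p_j)=1$. The \emph{vacuum} $T\mapsto\Phi_0(T)_{jj}$ is one such character. The next lemma is a form of the analysis of reducing projections in \cite[Section~7]{DM}.

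\begin{lemma}\label{lem:characters}
If $j\notin\Lambda_P$, the vacuum is the only character over $j$. If $j\in\Lambda_P$, there is exactly one character $\chi_{j,w}$ over $j$ with $\chi_{j,w}(u_j)=w$ for each $|w|\le1$, and there are no others. For each $T$, the function $w\mapsto\chi_{j,w}(T)$ belongs to the disc algebra.
\end{lemma}

\begin{proof}
A character $\chi$ over $j$ satisfies $\chi(T)=\chi(p_jTp_j)$, so it is determined by the numbers $\chi(e^n_{jj})$. Every character vanishes on $e^1_{ik}$ for $i\ne k$. Hence $\chi(e^n_{jj})=0$ whenever some cycle of length $n$ through $j$ visits another state. This settles the case $P_{jj}=0$. If $P_{jj}>0$ and such a cycle exists, then $(e^1_{jj})^n=e^n_{jj}$ forces $\chi(e^1_{jj})=0$, and again $\chi$ is the vacuum.

If $j\in\Lambda_P$, then $T\mapsto p_jTp_j$ is multiplicative, and $P^{(n)}_{jj}=P_{jj}^n$. So $u_j$ is a contraction which acts on $p_j\Fock_{\Arv(P)}p_j$ as the unilateral shift. By von Neumann's inequality, $p_j\tensor(P)p_j$ is isometrically the disc algebra, with generator $u_j$.
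\end{proof}

Fix a normalized isomorphism $\varphi:\tensor(P)\to\tensor(Q)$. By \eqref{eq:idempotent}, $\chi\mapsto\chi\circ\varphi$ is a bijection between the characters over $j$ of the two algebras. Thus $\Lambda_P=\Lambda_Q$, and we denote this set by $\Lambda$. For $j\in\Lambda$ we have
\[
\chi_{j,w}\circ\varphi=\chi_{j,\tau_j(w)},\qquad\text{where }\tau_j(w)=\chi_{j,w}(\varphi(u_j)).
\]
Both $\tau_j$ and its inverse belong to the disc algebra, so $\tau_j$ is a M\"obius automorphism of the disc. Put $a_j=\tau_j(0)$, $b_j=\tau_j^{-1}(0)$ and $r_j=|a_j|=|b_j|<1$. The formula for a disc automorphism gives, for $\mu\in\torus$,
\begin{equation}\label{eq:disc}
\tau_j(\mu b_j)=a_j\,\frac{1-\mu}{1-r_j^2\mu},\qquad\tau_j^{-1}(\mu a_j)=b_j\,\frac{1-\mu}{1-r_j^2\mu}.
\end{equation}

\subsection*{Rotations}
We need automorphisms that rotate the discs over different states by different angles. They will come from the leading coefficients of other automorphisms.

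\begin{lemma}\label{lem:leading}
Let $\theta$ be a normalized automorphism of $\tensor(P)$. There is a $\cc^\times$-valued cocycle $\ell$ for $P$ such that $\ell_1(j,j)=\Phi_0(\theta(e^1_{jj}))_{jj}$ whenever $P_{jj}>0$ and the right side is nonzero.
\end{lemma}

\begin{proof}
We compute in the algebra $\prod_n\Arv(P)_n$ of formal series. Put $f_j=\theta(p_j)$. The element $g_j=p_jf_jp_j$ has constant term $p_j$, so it has an inverse $g_j^{-1}$ in the corner at $j$. Then $f_j'=f_jg_j^{-1}f_j$ is an idempotent with $f_jf_j'=f_j'f_j=f_j'$. Hence $f_j-f_j'$ is an idempotent with zero constant term, which gives
\begin{equation}\label{eq:f}
f_j=f_jg_j^{-1}f_j .
\end{equation}

Regard $g_i$ as a scalar power series, and for $x\in p_i\tensor(P)p_j$ define $\kappa(x)=g_i^{-1}\theta(x)_{ij}\in\cc[[z]]$. Substituting \eqref{eq:f} into $\theta(x)=f_i\theta(x)f_j$ shows that $\kappa(x)\neq0$ when $x\ne0$. Substituting it into $\theta(xy)=\theta(x)f_j\theta(y)$ shows that $\kappa(xy)=\kappa(x)\kappa(y)$ for $y\in p_j\tensor(P)p_k$. Let $\ell_n(i,j)$ be the lowest nonzero coefficient of $\kappa(e^n_{ij})$. This cocycle has the required property.
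\end{proof}

\begin{proposition}\label{prop:rotations}
For every function $\lambda:(0,1)\to\torus$ there is a graded isometric automorphism $\gamma$ of $\tensor(P)$, fixing $\linf$, such that $\gamma(u_j)=\lambda(r_j)u_j$ for all $j\in\Lambda$ with $r_j>0$.
\end{proposition}

\begin{proof}
For each $\mu\in\torus\setminus\{1\}$, apply Lemma~\ref{lem:leading} to $\theta_\mu=\varphi^{-1}\alpha_\mu\varphi$. Together these cocycles form a cocycle $\ell$ with values in the multiplicative group $\Gamma$ of all functions $\torus\setminus\{1\}\to\cc^\times$. For $j\in\Lambda$ we have $\chi_{j,0}(\theta_\mu(u_j))=\tau_j(\mu b_j)$. If $r_j>0$, then \eqref{eq:disc} gives
\[
\ell_1(j,j)=P_{jj}^{-1/2}a_jF_{r_j},\qquad\text{where }F_r(\mu)=\frac{1-\mu}{1-r^2\mu}.
\]
The rational functions $F_r$, $0<r<1$, have distinct poles, none of which is a zero of another. So they are multiplicatively independent modulo constants. On the subgroup generated by them and the constants, there is therefore a $\torus$-valued homomorphism which is trivial on constants and sends $F_r$ to $\lambda(r)$. Since $\torus$ is divisible, it extends to a homomorphism $\omega:\Gamma\to\torus$. Let $\gamma$ be induced by entrywise multiplication by the cocycle $\omega\circ\ell$.
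\end{proof}

We can now apply the disc trick of \cite{DRS}, in the simultaneous form of \cite[Theorem~7.24]{DM}, and pass to the associated graded map as in \cite[Section~6]{DM}.

\begin{proposition}\label{prop:similarity}
There is a similarity $V:\Arv(P)\to\Arv(Q)$, with $V_0$ the identity, such that $\|V_n\|\le\|\varphi\|^2\|\varphi^{-1}\|$ and $\|V_n^{-1}\|\le\|\varphi\|\,\|\varphi^{-1}\|^2$ for all $n$.
\end{proposition}

\begin{proof}
For $0<r<1$, choose $\lambda(r)\in\torus$ with real part $(1+r^2)/2$. Then $|1-\lambda(r)|^2=1-r^2=|1-r^2\lambda(r)|^2$, so
\[
\lambda'(r)=\frac{1-r^2\lambda(r)}{1-\lambda(r)}\in\torus .
\]
Proposition~\ref{prop:rotations}, applied to $(\varphi,\lambda)$ and to $(\varphi^{-1},\lambda')$, gives automorphisms $\gamma$ of $\tensor(P)$ and $\gamma'$ of $\tensor(Q)$. Consider the normalized isomorphism
\[
\psi=\varphi\circ\gamma\circ\varphi^{-1}\circ\gamma'\circ\varphi .
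\]
If $j\in\Lambda$ and $r_j>0$, then $\chi_{j,0}\circ\psi=\chi_{j,w}$, where by \eqref{eq:disc}
\[
w=\tau_j\big(\lambda'(r_j)\,\tau_j^{-1}(\lambda(r_j)a_j)\big)=\tau_j(b_j)=0 .
\]
Over every other state, each factor of $\psi$ preserves the vacuum. Hence $\Phi_0\psi=\Phi_0$, and $\Phi_0\psi^{-1}=\Phi_0$.

In either algebra, let $J_n$ be the closed ideal on which $\Phi_0,\dots,\Phi_{n-1}$ vanish. We have shown that $\psi(J_1)=J_1$, and we claim that $\psi(J_n)\subseteq J_n$ for all $n\geq1$. Let $T\in J_n$. Each $p_iTp_j$ is a norm limit of linear combinations of the $e^m_{ij}$ with $m\ge n$, and $e^m_{ij}$ is a product of $m$ elements of $J_1$. So $\psi(p_iTp_j)\in J_n$. Suppose that the lowest nonzero Fourier coefficient of $\psi(T)$ had degree $m<n$. Since $\psi$ is normalized, we would get
\[
p_i\,\Phi_m\psi(T)\,p_j=\Phi_m\big(\psi(p_i)\psi(T)\psi(p_j)\big)=0
\]
for all $i$ and $j$, a contradiction. This proves the claim, and the same argument applies to $\psi^{-1}$.

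It follows that the maps $V_n=\Phi_n\psi|_{\Arv(P)_n}$ are multiplicative, with inverses $\Phi_n\psi^{-1}|_{\Arv(Q)_n}$. The estimates hold because $\gamma$ and $\gamma'$ are isometric.
\end{proof}

\subsection*{Main results}
For a permutation $\sigma$ of $\Omega$, let $Q^\sigma$ be the matrix $(Q_{\sigma(i)\sigma(j)})$.

\begin{theorem}[Algebraic classification over countable state spaces]\label{thm:B}
Let $P$ and $Q$ be stochastic matrices over a countable set $\Omega$. The following are equivalent.
\begin{enumerate}
\item There is a similarity from $\Arv(P)$ to $\Arv(Q)$.
\item There is a graded completely bounded isomorphism from $\tensor(P)$ to $\tensor(Q)$.
\item There is an algebraic isomorphism from $\tensor(P)$ to $\tensor(Q)$.
\item There are a permutation $\sigma$ for which $Q^\sigma$ has the same directed graph as $P$, a positive cocycle $c$ for $P$, and a constant $K$, such that whenever $P^{(n)}_{ij}>0$,
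\[
K^{-1}\le\frac{(Q^\sigma)^{(n)}_{ij}}{c_n(i,j)\,P^{(n)}_{ij}}\le K .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. The implication (3)$\Rightarrow$(1) follows from automatic continuity, Lemma~\ref{lem:diagonal} and Proposition~\ref{prop:similarity}.

Let $V$ be a similarity, and write $V_0(p_i)=p_{\sigma(i)}$. Then $V_n$ maps the corner $(i,j)$ bijectively onto the corner $(\sigma(i),\sigma(j))$. So $P$ and $Q^\sigma$ have the same graph, and $V_n(e^n_{ij})=v_n(i,j)e^n_{\sigma(i)\sigma(j)}$ for a $\cc^\times$-valued cocycle $v$. By \eqref{eq:norm}, (4) holds with $c=|v|^2$. Conversely, if (4) holds, then \eqref{eq:norm} shows that $V_n(x)_{\sigma(i)\sigma(j)}=c_n(i,j)^{1/2}x_{ij}$ defines a similarity.
\end{proof}

For irreducible matrices the cocycle can be eliminated. With $K=1$, condition (2) below is the criterion for unitary isomorphism in \cite[Theorem~3.8]{DM}, and condition (3) is the Doob equivalence of \cite{CDHLZ}.

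\begin{corollary}\label{cor:doob}
Let $P$ and $Q$ be irreducible. The following are equivalent.
\begin{enumerate}
\item $\tensor(P)$ and $\tensor(Q)$ are algebraically isomorphic.
\item There are $\sigma$ and $K$ such that $R=Q^\sigma$ has the same graph as $P$ and, whenever $P^{(n)}_{ij}P^{(m)}_{jk}>0$,
\[
K^{-1}\,\frac{P^{(n)}_{ij}P^{(m)}_{jk}}{P^{(n+m)}_{ik}}\le\frac{R^{(n)}_{ij}R^{(m)}_{jk}}{R^{(n+m)}_{ik}}\le K\,\frac{P^{(n)}_{ij}P^{(m)}_{jk}}{P^{(n+m)}_{ik}} .
\]
\item There are $\sigma$, $K$, $s>0$ and $h:\Omega\to(0,\infty)$ such that, for all $n$, $i$ and $j$,
\[
K^{-1}s^n\frac{h(j)}{h(i)}P^{(n)}_{ij}\le(Q^\sigma)^{(n)}_{ij}\le Ks^n\frac{h(j)}{h(i)}P^{(n)}_{ij} .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:B} gives (3)$\Rightarrow$(1)$\Rightarrow$(2). Assume (2), and put $\delta=\log K$ and $D_n(i,j)=\log(R^{(n)}_{ij}/P^{(n)}_{ij})$. Then
\[
|D_{n+m}(i,k)-D_n(i,j)-D_m(j,k)|\le\delta .
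\]
Fix a state $o$, and write $d_n=D_n(o,o)$ for the return times $n\geq1$ of $o$. Comparing $d_{nm}$ with $md_n$ and with $nd_m$ gives $|d_n/n-d_m/m|\le\delta/n+\delta/m$. So there is a real $t$ with $|d_n-nt|\le\delta$ for all return times $n$. Subtract $nt$ from each $D_n$, which does not affect the displayed inequality.

For each $i$, choose $n_i,m_i\geq1$ with $P^{(n_i)}_{oi}>0$ and $P^{(m_i)}_{io}>0$, and put $H(i)=D_{n_i}(o,i)$. The cycles $o\to i\to j\to o$ and $o\to j\to o$ give
\[
|H(i)+D_n(i,j)+D_{m_j}(j,o)|\le3\delta,\qquad|H(j)+D_{m_j}(j,o)|\le2\delta .
\]
Hence $|D_n(i,j)-H(j)+H(i)|\le5\delta$, and (3) holds with $s=e^t$ and $h=e^H$.
\end{proof}

For finite essential matrices, the algebraic isomorphism class of $\tensor(P)$ depends only on the graph of $P$ \cite[Theorem~7.28]{DM}. That part of the finite theorem does not extend, even to irreducible recurrent matrices.

\begin{example}
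For $0<t<1/2$, let $P_t$ be the random walk on $\mathbb Z$ which moves to each neighbor with probability $t$ and stays put with probability $1-2t$. These matrices are recurrent and have the same graph, but their tensor algebras are pairwise algebraically non-isomorphic.

Indeed, suppose that $P_t$ and $P_{t'}$ satisfy Corollary~\ref{cor:doob}(3). Every automorphism of the graph preserves $P_{t'}$, so we may take $\sigma$ to be the identity. By recurrence, the $n$-th roots of the return probabilities have upper limit $1$ for both walks, so $s=1$. Multiplying the inequalities for the entries $(0,n)$ and $(n,0)$ of the $n$-th powers gives $K^{-2}\le(t'/t)^{2n}\le K^2$ for all $n$. Hence $t=t'$.
\end{example}

\end{document}
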